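# Area-minimizing surfaces without characteristic points in the first Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider area-minimizing surfaces in the first Heisenberg group that are locally intrinsic graphs of continuous functions. If no smooth surface touches such a surface with a horizontal tangent plane, we show that it is ruled by horizontal lines and is Euclidean Lipschitz. If it also minimizes in the whole group, it is a vertical plane. In particular, this solves the Bernstein problem for $C^1_{\mathbb H}$ graphs. We also characterize all area-minimizing ruled intrinsic graphs in a slab.

## 1. Introduction

Write $\mathbb H=\mathbb R^3$, with product $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+yx')$ and orthonormal horizontal frame
$$X=\partial_x+y\partial_z,\qquad Y=\partial_y .$$
The third coordinate used in [Y] is $xy/2-z$. The perimeter $\operatorname{Per}(E;W)$ is the total variation of $(X1_E,Y1_E)$ in $W$. A set $E$ *minimizes perimeter* in an open set $\Omega$ if it has locally finite perimeter there and $\operatorname{Per}(E;W)\le \operatorname{Per}(F;W)$ whenever $E\triangle F\Subset W\Subset\Omega$.

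For $f$ continuous on an open set $\omega\subset\mathbb R^2$, the *intrinsic graph* and the *epigraph* of $f$ are
$$\Gamma_f=\{y=f(x,z)\},\qquad E_f=\{y>f(x,z)\}.$$
They lie in the cylinder $\{(x,z)\in\omega\}$, which we denote by $\omega\times\mathbb R$.

Let $E$ be open and $S=\Omega\cap\partial E$. We use the following terms.

- $S$ is a *$C^0$ boundary* if, near each point of $S$ and after a rotation of $\mathbb H$, the set $E$ coincides with $E_f$ for some continuous $f$.
- $S$ is *area-minimizing* if $E$ minimizes perimeter in $\Omega$.
- $S$ is *ruled* if each $p\in S$ lies on a horizontal line whose component in $\Omega$ through $p$ is contained in $S$.
- $S$ is $C^1_{\mathbb H}$ if locally $E=\{\phi>0\}$, where $\phi,X\phi,Y\phi$ are continuous and $(X\phi,Y\phi)\neq0$.

Every $C^1_{\mathbb H}$ boundary is a $C^0$ boundary [FSS]. If $f$ and the distribution $\nabla^ff=f_x+(f^2/2)_z$ are continuous, then $\Gamma_f$ is $C^1_{\mathbb H}$ [BS]. Such graphs can be fractal in the Euclidean sense.

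### Previous results

An entire stable intrinsic graph is known to be a vertical plane when $f$ is $C^2$ [BSV], $C^1$ [GaR], or locally Lipschitz [NS]. The same holds when $f\in W^{1,q}_{\rm loc}$ with $q>4$ and $e^{c|f_z|}\in L^1_{\rm loc}$ for some $c>0$ [NSV]. There are versions for complete noncharacteristic surfaces of class $C^2$ [DGNP, HRR], $C^1$ [GaR], and $(X,Y)$-Lipschitz [GiR].

Young [Y] proved that an entire area-minimizing continuous graph is a vertical plane *provided that it is ruled*. He also characterized the minimizers in a slab among ruled graphs symmetric about the $z$-axis. Monti and Vianello [MV] proved that minimizers are ruled and Lipschitz under an a priori hypothesis weaker than Lipschitz continuity, and then applied Young's theorem.

Some hypothesis is needed, since $f=\operatorname{sgn}(z)|z|^{1/2}$ is an entire minimizer [P, MSV]. The Bernstein problem for $C^1_{\mathbb H}$ graphs is posed as open in [Y]. Whether $C^1_{\mathbb H}$ minimizers are ruled is posed as open in [NSV]. The recent paper [GV], which gives counterexamples in all higher Heisenberg groups, lists the optimal regularity hypothesis in $\mathbb H$ as open.

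### New results

**Definition.** A point $p\in S$ is *characteristic* if there is a smooth function $\phi$ near $p$ such that $d\phi(p)\ne0$, $X\phi(p)=Y\phi(p)=0$, and $\phi|_S$ has a local maximum at $p$.

For $C^2$ surfaces this is the usual notion.

**Theorem A (regularity).** *For an area-minimizing $C^0$ boundary $S$ in an open set $\Omega\subset\mathbb H$, the following are equivalent.*

1. *$S$ has no characteristic points.*
2. *$S$ is ruled.*
3. *In every local representation $S=\Gamma_f$, both $f$ and $\nabla^ff$ are locally Lipschitz in the Euclidean sense.*
4. *$S$ is $C^1_{\mathbb H}$.*

**Theorem B (Bernstein theorem).** *A nonempty area-minimizing $C^0$ boundary in $\mathbb H$ without characteristic points is a vertical plane.*

*In particular, if $f\in C(\mathbb R^2)$ and $\Gamma_f$ is area-minimizing, then $f=ax+b$ under either of the following assumptions:*

- *$\Gamma_f$ is $C^1_{\mathbb H}$;*
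- *at every point $(x,z)$,*
$$f(x,z+\zeta)-f(x,z)=o(|\zeta|^{1/2})\quad\text{as }\zeta\to0. \tag{1.1}$$

Ruled graphs satisfy (1.1), so Theorem B contains Young's Bernstein theorem. Condition (1.1) also holds for $f\in C^{0,\gamma}_{\rm loc}$ with $\gamma>1/2$, and for $f\in W^{1,4}_{\rm loc}$. The example above shows that $o$ cannot be replaced by $O$.

Let $\mathcal P$ be the space of polynomials of degree at most two. The horizontal lines not parallel to $Y$ are the curves $(x,P'(x),P(x))$ with $P\in\mathcal P$. We identify such a line with $P$ and call $P''$ its slope.

**Theorem C (slabs).** *Let $f$ be continuous on $(-1,1)\times\mathbb R$, and suppose that $\Gamma_f$ has no characteristic points. Then $\Gamma_f$ is area-minimizing in $\{|x|<1\}$ if and only if it is ruled and any two rulings $P\le\tilde P$ satisfy*
$$\tilde P-P=a(1-x)^2+2b(1-x^2)+c(1+x)^2\qquad\text{with }a,b,c\ge0 .$$
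*In that case $|f(x,z)-f(x,z')|\le 2|z-z'|/(1-|x|)$.*

The function $f=-2z/(1-x)$ shows that the estimate is sharp. Theorem 1.1 of [Y] is the case in which all rulings are even polynomials, and the surfaces of [Y, Theorem 1.2] have $b=0$.

We use minimality rather than stability. This is unavoidable, since the broken planes of [NS] are ruled and are stable under smooth perturbations of $f$. We do not treat minimizers whose boundaries are not locally continuous intrinsic graphs.

### Methods

Section 3 treats minimizers as viscosity solutions, as in [CC]. It uses a sup-convolution (cf. [J]) and a continuity principle for horizontal segments modelled on the *Kontinuitätssatz* of complex analysis. See [KLZZ] for related links between viscosity inequalities and horizontal convexity. Section 4 compares a minimizer with a cut-off translate of itself, an idea used for nonlocal perimeters in [SV]. Section 5 follows Young's observation that competitors should change the way horizontal curves are connected.

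## 2. Preliminaries

### Symmetries

Left translations and the reflections $(x,y,z)\mapsto(x,-y,-z)$ and $(x,y,z)\mapsto(-x,y,-z)$ preserve perimeter. For $P\in\mathcal P$, $\xi\in\mathbb R$ and $\delta,t>0$, we also use the change of variables
$$x=\xi+\delta\hat x,\qquad y=P'(x)+(t/\delta)\hat y,\qquad z=P(x)+t\hat z. \tag{2.1}$$
It preserves horizontal lines, intrinsic graphs and characteristic points, and its Jacobian is $t^2$.

### Cusps

By Taylor's formula, $0\in S$ is characteristic if and only if $S$ misses, near $0$, one of the two sets $\{\pm z>K(x^2+y^2)\}$ for some $K>0$.

Say that $f$ has a *cusp* at $(x,z)$ if $|f(x,z+\zeta)-f(x,z)|\ge c|\zeta|^{1/2}$ for some $c>0$ and all small $\zeta$ of one sign. Restricting the paraboloid to $x=0$ shows that a characteristic point of $\Gamma_f$ is a cusp. Thus (1.1) excludes characteristic points.

A $C^1_{\mathbb H}$ boundary has no characteristic points either. At $0\in S$ its defining function is Pansu differentiable (see [FSS]), that is,
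$$\phi=ax+by+o(|x|+|y|+|z|^{1/2}),\qquad (a,b)\neq0.$$
So $\phi$ changes sign on each disc $\{z=\pm r^2,\ K(x^2+y^2)<r^2\}$ when $r$ is small.

### Ruled graphs

A *trajectory* of $f$ is a solution of $g'=f(x,g)$. A *ruling over an interval $I$* is a polynomial $P\in\mathcal P$ that is a trajectory on $I$.

We say that $f$ is in *standard position* if $f(0,0)=0$, $[-r,r]^2\subset\omega$, and $|f|<1$ on this square. We then put
$$\ell=r/100,\qquad I=[-\ell,\ell].$$
A left translation achieves this at any point of the graph. Every trajectory through $I\times[-0.9r,0.9r]$ extends to $I$ and has oscillation at most $2\ell$ there.

Two rulings over a compact interval $I$ are tangent wherever they meet. Their difference has degree at most two, so it does not change sign. Hence a ruling is determined by its mean value $s$ over $I$, and we denote it by $P_s$. By equivalence of norms on $\mathcal P$,
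$$\|P_s-P_{s'}\|\le C|s-s'|.$$

Suppose that $\Gamma_f$ is ruled and that the closed region between two rulings over $I$ lies in $\omega$. Then every intermediate value of $s$ occurs. Indeed, the set of values is closed. It has no gaps, because a ruling through a point strictly between two rulings stays between them.

Thus a ruled graph in standard position gives a nondecreasing Lipschitz family $P_s$, $|s|\le r/2$, with $|P_s-s|\le2\ell$ on $I$. Where the derivative exists, put
$$J_s=\partial_sP_s\in\mathcal P.$$
It is nonnegative on $I$ and has mean $1$.

If $D\in\mathcal P$ does not change sign on $[x-\lambda,x+\lambda]$, then
$$|D'(x)|\le |D(x)|/\lambda+\lambda|D''|/2. \tag{2.2}$$

**Lemma 2.1.** *If $\Gamma_f$ is ruled, then $f$ satisfies (1.1).*

*Proof.* Work in standard position. Let $\zeta_n\to0$ and $P_{s_n}(0)=\zeta_n$. Pass to a subsequence with $s_n\to s$, and put $D_n=P_{s_n}-P_s$. Then $D_n(0)=\zeta_n$, $D_n'(0)=f(0,\zeta_n)$, and $D_n''\to0$. Taking $\lambda=K|\zeta_n|^{1/2}$ in (2.2) gives $\limsup|f(0,\zeta_n)|/|\zeta_n|^{1/2}\le1/K$ for every $K$. ∎

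### Area

Call $f\in C(\omega)$ a *minimizer* if $E_f$ minimizes perimeter in some neighbourhood of $\Gamma_f$. When we compare functions that agree outside a compact set $K\subset\omega$, we write $\mathcal A(G)$ for the perimeter of $E_G$ over a fixed relatively compact neighbourhood of $K$. A minimizer $f$ satisfies $\mathcal A(G)\ge\mathcal A(f)$ whenever $G=f$ outside $K$ and $\|G-f\|_\infty\le\varepsilon_0$, where $\varepsilon_0=\varepsilon_0(f,K)>0$.

We use the standard inequality
$$\operatorname{Per}(E\cap F;W)+\operatorname{Per}(E\cup F;W)\le\operatorname{Per}(E;W)+\operatorname{Per}(F;W). \tag{2.3}$$

Put $L(\theta)=\sqrt{1+\theta^2}$. Let $g(x,s)$ be nondecreasing in $s$ on a compact rectangle, with $g$ and $g_x$ Lipschitz. Two curves $g(\cdot,s)$ that meet at an interior value of $x$ are tangent there. So $G(x,g)=g_x$ defines a continuous function on the interior of the swept region. The perimeter of $E_G$ over that region is
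$$\iint L(g_{xx})\,\partial_sg\,dx\,ds. \tag{2.4}$$

To verify this, note that for test functions $\phi$,
$$\int_{E_G}(X\phi,Y\phi)=\iint\phi(x,g_x,g)\,(g_{xx},-1)\,\partial_sg\,dx\,ds.$$
For smooth $g$ with $\partial_sg>0$ this is the divergence theorem. The general case follows by mollifying $g+\varepsilon s$. The map $(x,s)\mapsto(x,g_x,g)$ is injective on $\{\partial_sg>0\}$, so taking total variations gives (2.4).

## 3. Minimizers without characteristic points are ruled

For a smooth function $h(x,z)$, define functions of $(x,y,z)$ by
$$\vartheta_h=Xh,\qquad \kappa_h=(X+\vartheta_hY)\vartheta_h .$$
Suppose that $\Gamma_h$ corresponds to $\Gamma_{\hat h}$ under (2.1), and put $k=t/\delta^2$. Since $X+P''Y=\delta^{-1}\hat X$ and $Y=(\delta/t)\hat Y$, we have
$$\vartheta_h=P''+k\vartheta_{\hat h},\qquad \kappa_h=(k/\delta)\kappa_{\hat h}. \tag{3.1}$$

**Lemma 3.1.** *Let $F\in C(\omega)$ have an epigraph of locally finite perimeter, and let $h$ be smooth with $\{h>F\}\Subset\omega$. Then*
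$$\mathcal A(F)-\mathcal A(\max\{F,h\})\ge\int_{\{F<y<h\}}\frac{\kappa_h}{L(\vartheta_h)^3}.$$

*Proof.* The unit horizontal field $\nu=(Y-\vartheta_hX)/L(\vartheta_h)$ is the inner horizontal normal of $E_h$ on $\Gamma_h$. Its divergence is $-\kappa_h/L(\vartheta_h)^3$. Testing the horizontal derivatives of $1_{E_F\cup E_h}$ and $1_{E_h}$ against $\nu$ gives
$$\mathcal A(\min\{F,h\})-\mathcal A(h)\ge-\int_{\{F<y<h\}}\operatorname{div}\nu.$$
Now apply (2.3). ∎

Call $f\in C(\omega)$ a *viscosity solution* if the following hold at the point of contact:

- $\kappa_h\le0$ whenever a smooth $h$ touches $f$ locally from below;
- $\kappa_h\ge0$ whenever a smooth $h$ touches $f$ locally from above.

This notion is invariant under the symmetries of Section 2.

Minimizers are viscosity solutions. Indeed, suppose that $h$ touches from below at $p\in\omega$ with $\kappa_h>0$. Applying Lemma 3.1 near $p$ to $h-|\cdot-p|^4+\varepsilon$ contradicts minimality. The other inequality follows by reflection.

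There is an equivalent formulation. Let $\phi$ be smooth, let $\phi|_{\Gamma_f}$ have a local maximum at $p$, and suppose that $Y\phi(p)\neq0$. Choose the constant $\vartheta$ so that $T=X+\vartheta Y$ satisfies $T\phi(p)=0$. The viscosity condition says that
$$T^2\phi(p)\le0. \tag{3.2}$$
To see this, write $\phi-\phi(p)=a\cdot(y-h)$ with $a$ smooth and $a(p)=Y\phi(p)$. Then $T^2\phi(p)=-a(p)\kappa_h(p)$.

Ruled graphs are viscosity solutions, because restricting $\phi$ to a ruling through $p$ gives (3.2). We prove a converse.

**Proposition 3.2.** *Let $f$ be a viscosity solution such that $\Gamma_f$ has no characteristic points. Then every point of $\Gamma_f$ lies on a nondegenerate horizontal segment in $\Gamma_f$, and every such compact segment extends in $\Gamma_f$ beyond both endpoints. In particular, $\Gamma_f$ is ruled.*

For the rest of this section, $f$ is as in the proposition.

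**Lemma 3.3 (continuity principle).** *Let $\sigma_n\to\sigma$ be nondegenerate compact horizontal segments in $\omega\times\mathbb R$, with $\sigma$ not parallel to $Y$. If $\sigma_n\subset E_f$ and the endpoints of $\sigma$ lie in $E_f$, then $\sigma\subset E_f$.*

*Proof.* Suppose that $\sigma$ meets $\Gamma_f$. Let $\sigma_n$ be given by $Q_n\in\mathcal P$ over an interval $I_n$, and put
$$w_n=(y-Q_n'(x))^2+\big(z-Q_n(x)-x(y-Q_n'(x))\big)^2 .$$
For a small fixed $c>0$ and large $n$, the tube $\{x\in I_n,\ w_n\le c\}$ is compact in $\omega\times\mathbb R$, and its two ends miss $\Gamma_f$. The minimum of $w_n$ on the part of $\Gamma_f$ in the tube is positive and tends to zero. Fix $n$ for which it is less than $c$.

By (2.1) we may assume that $Q_n=0$. Then $w=w_n=y^2+(z-xy)^2$, and $Xw=0$. The set $M$ of minimum points is compact and lies in the interior of the tube. On $M$ we have $w>0$, so $dw\ne0$. As there are no characteristic points, $Yw\neq0$ on $M$.

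For $\Lambda,\varepsilon>0$, maximize $\phi=\varepsilon e^{\Lambda x}-w$ on the part of $\Gamma_f$ in the tube. For fixed $\Lambda$, the maximum points approach $M$ as $\varepsilon\to0$. At such a point, (3.2) applies with $\vartheta=\varepsilon\Lambda e^{\Lambda x}/Yw$. For small $\varepsilon$ it gives
$$0\ge\varepsilon\Lambda^2e^{\Lambda x}-\vartheta XYw-\vartheta^2Y^2w\ge\varepsilon e^{\Lambda x}(\Lambda^2-C\Lambda),$$
where $C$ is independent of $\Lambda$ and $\varepsilon$. Choosing $\Lambda>C$ gives a contradiction. ∎

**Lemma 3.4.** *The function $f$ has no cusps.*

*Proof.* Otherwise, using the symmetries, we may assume that $f$ is in standard position and that $f(0,z)\le-c\sqrt z$ for small $z>0$.

Fix a small $\mu_0>0$. For $q\in E_f$ near $0$ and $|\mu|\le\mu_0$, consider the segment from $q$ to the plane $y=1$ in direction $Y+\mu X$. It lies over $[-r,r]^2$, and its endpoints lie in $E_f$. For $\mu=0$ the whole segment lies in $E_f$. By openness and Lemma 3.3, the same holds for all $|\mu|\le\mu_0$.

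Now let $q'=(x,y,z)$ be near $0$, with $z>K(x^2+y^2)$. Moving backwards from $q'$ along one of $Y\pm\mu_0X$, we reach a point $q=(0,y_0,z_0)$ with
$$y_0^2+|z_0-z|\le C(x^2+y^2),$$
where $C$ depends only on $\mu_0$. If $K$ is large, then $z_0>y_0^2/c^2$. So $q\in E_f$, and hence $q'\in E_f$. Thus $0$ is characteristic, a contradiction. ∎

Put $f$ in standard position and let $U=(-\ell,\ell)\times(-r/2,r/2)$. Trajectories need not be unique. For $p=(x_p,z_p)\in U$, let $\overline g_p$ and $\underline g_p$ be the largest and smallest trajectories on $I$ through $p$.

**Lemma 3.5.** *The derivative $\overline g_p'$ is convex to the right of $x_p$ and concave to the left. The derivative $\underline g_p'$ is concave to the right and convex to the left.*

*Proof.* For small $\varepsilon>0$, define near $[-r,r]^2$
$$f^\varepsilon(x,z)=\max_{a^2+b^2\le\varepsilon^2}\big[f(x,z+a+bx)-b\big].$$
Then $f^\varepsilon$ is continuous, $f^\varepsilon>f$, and $f^\varepsilon\to f$ uniformly. Its epigraph is an intersection of left translates of $E_f$, so it satisfies the conclusion of Lemma 3.3.

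*Step 1: $f^\varepsilon$ is Lipschitz in $z$.* Put $c_x=\varepsilon\sqrt{1+x^2}$. Substituting $c=a+bx$ gives
$$f^\varepsilon(x,z)=\max_{|c|\le c_x}\big[f(x,z+c)+\beta(x,c)\big],\qquad \beta(x,c)=\frac{\sqrt{c_x^2-c^2}-cx}{1+x^2}.$$
A maximum at $c=\pm c_x$ would give a cusp of $f$ at $(x,z\pm c_x)$. So by Lemma 3.4 and compactness, there is $\eta>0$ such that all maximizers, for $(x,z)\in[-r,r]^2$, satisfy $|c|\le c_x-2\eta$.

If $c$ is a maximizer at $(x,z)$ and $|z-z'|<\eta$, then
$$f^\varepsilon(x,z')\ge f(x,z+c)+\beta(x,c+z-z')\ge f^\varepsilon(x,z)-\Lambda|z-z'|,$$
with $\Lambda$ depending on $\varepsilon$ and $\eta$.

*Step 2: the trajectory $g$ of $f^\varepsilon$ through $p$ has convex derivative.* Otherwise there are arbitrarily short intervals $[x_1,x_2]$ in whose interior $g'$ lies strictly above its chord $l$. Put $d=x_2-x_1$, $M=\max_{[x_1,x_2]}(g'-l)>0$, and
$$Q_\lambda(x)=g(x_1)+\int_{x_1}^x(l+\lambda),\qquad M/2\le\lambda\le2M.$$
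On $[x_1,x_2]$ we have $|Q_\lambda-g|\le2Md$. For small $d$ it follows that
$$|f^\varepsilon(x,Q_\lambda)-g'|\le2\Lambda Md<M/2.$$
So all the segments $Q_\lambda$ have their endpoints in $E_{f^\varepsilon}$. The segment $Q_{2M}$ lies in $E_{f^\varepsilon}$, while $Q_{M/2}$ does not. This contradicts the continuity principle.

*Step 3.* Since $f^\varepsilon>f$, the curve $g$ lies above every trajectory of $f$ through $p$ to the right of $x_p$, and below every such trajectory to the left. As $\varepsilon\to0$, a subsequence converges in $C^1$ to a trajectory of $f$. The limit therefore equals $\overline g_p$ on the right and $\underline g_p$ on the left. This proves the two convexity statements. Reflection gives the two concavity statements. ∎

*Proof of Proposition 3.2.* Write $g''\ge m$ when $g'-mx$ is nondecreasing, and similarly for $g''\le m$. Let $\overline\theta_\pm(p)$ and $\underline\theta_\pm(p)$ be the right and left derivatives of $\overline g_p'$ and $\underline g_p'$ at $x_p$. By Lemma 3.5 they exist, with $\overline\theta_\pm<\infty$ and $\underline\theta_\pm>-\infty$. Moreover,
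$$\overline g_p''\ge\overline\theta_\pm(p),\qquad\underline g_p''\le\underline\theta_\pm(p)\qquad\text{on the whole corresponding side of }x_p. \tag{3.3}$$

All trajectories through $p$ have the same value and derivative at $x_p$. Comparing their second-order expansions gives $\underline\theta_\pm\le\overline\theta_\pm$, so these numbers are finite. It also gives the following criterion:

> $\overline\theta_\pm(p)\ge m$ if and only if some trajectory through $p$ satisfies $g''\ge m$ on a one-sided neighbourhood of $x_p$ on that side.

*Step 1: two closed sets.* By this criterion, (3.3) and Arzelà–Ascoli, the sets $A_m^\pm=\{\overline\theta_\pm\ge m\}$ are closed in $U$. If $p\in A_m^+$, the points of $\overline g_p$ just to the right of $p$ lie in $A_m^-$, and so $p\in A_m^-$. The converse is symmetric. Hence
$$A_m:=A_m^+=A_m^-=\{p\in U:\overline g_p''\ge m\text{ on }I\}.$$
If $p\in A_m$, then all points of $\overline g_p$ in $U$ lie in $A_m$.

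The set $B_m=\{p\in U:\underline g_p''\le m\text{ on }I\}$ has the analogous properties. Since $\underline\theta_+\le\overline\theta_+$, we have $A_m\cup B_m=U$ for every $m$. Each point of $U$ lies in $A_m\cap B_m$ for some $m$.

*Step 2: if $p,q\in A_m\cap B_m$ lie on a common trajectory, then*
$$f(q)-f(p)=m(x_q-x_p). \tag{3.4}$$
Say $x_p<x_q$. We have $\overline g_p\le\overline g_q$ at $x_p$ and $\overline g_p\ge\overline g_q$ at $x_q$. So these trajectories meet over $[x_p,x_q]$, and they have the same derivative where they meet. Following first $\overline g_p$ and then $\overline g_q$ gives "$\ge$" in (3.4). The smallest trajectories give "$\le$".

*Step 3: if $0\in A_m\cap B_m$, then $mx^2/2$ is a trajectory.* Fix a small $\eta>0$ and put $p_0=0$. Given $p_j\in A_m\cap B_m$ with abscissa $j\eta$, consider the vertical segment between $\underline g_{p_j}$ and $\overline g_{p_j}$ at abscissa $(j+1)\eta<\ell$. Its top lies in $A_m$, its bottom lies in $B_m$, and these closed sets cover it. So it contains a point $p_{j+1}\in A_m\cap B_m$.

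A trajectory joins $p_{j+1}$ to $p_j$: follow any trajectory backwards until it meets $\underline g_{p_j}$ or $\overline g_{p_j}$, and then follow that curve. Concatenating these pieces and using (3.4), we get a trajectory $g$ with $g(0)=0$ and $g'(j\eta)=mj\eta$ for all $j$. As $\eta\to0$, a subsequence converges in $C^1$ to $mx^2/2$ on $[0,\ell]$. The same argument works on $[-\ell,0]$.

Thus a horizontal segment in $\Gamma_f$ passes through $0$. If a given segment of slope $m$ in $\Gamma_f$ ends at $0$, the criterion gives $0\in A_m\cap B_m$, and Step 3 extends it. ∎

## 4. The rulings of a minimizer do not focus

**Proposition 4.1.** *Let $f$ be a ruled minimizer in standard position. Then $J_s>0$ on $(-\ell,\ell)$ for almost every $|s|\le r/4$.*

We compare $f$ with its vertical translate by $t$. Their maximum is minimizing up to an error $O(t^2)$. If the rulings focus, the maximum has corners whose removal saves much more than this. The next lemma detects these corners.

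Put
$$O=\{-1<z<2+x^2\},\qquad \hat V=\{|x|<\tfrac12,\ |z-1-x^2|<\tfrac12\}.$$

**Lemma 4.2.** *Let $u\in C(O)$ have a ruled graph, with $0$ and $1+x^2$ among its rulings. On $\hat V$, put $F(x,z)=\max\{u(x,z),u(x,z-1)\}$. Then some smooth $h$ touches $F$ from below with $\kappa_h>0$ at the point of contact.*

*Proof.* Suppose not. A function touching $F$ from above touches one of two ruled graphs from above, so $F$ is a viscosity solution. By Lemma 2.1, $F$ satisfies (1.1). Hence horizontal segments in $\Gamma_F$ extend, by Proposition 3.2.

Suppose that $D\in\mathcal P$ satisfies $0\le D\le1+x^2$ on $\mathbb R$, and that $D(x_0)=1$ with $x_0\neq0$. Then $D''\ge0$, and $D(0)\le1$ gives
$$x_0D'(x_0)\ge\tfrac12D''x_0^2\ge0.$$
If $x_0D'(x_0)=0$, it follows that $D\equiv1$.

Rulings of $u$ through points strictly between $0$ and $1+x^2$ stay between these curves. Apply the preceding observation to a ruling through $(x_0,1)$, and to $1+x^2$ minus a ruling through $(x_0,x_0^2)$. For $x_0\ne0$ we get:

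- $x_0u(x_0,1)\ge0$, with equality only if $1$ is a ruling of $u$;
- $x_0\big(2x_0-u(x_0,x_0^2)\big)\ge0$, with equality only if $x^2$ is a ruling of $u$.

By the first inequality, $F(x,1)=\max\{u(x,1),0\}=0$ for $x\le0$. This segment extends past $x=0$, which forces equality for some $x_0>0$. So $1$ is a ruling of $u$.

By the second, $F(x,1+x^2)=\max\{2x,u(x,x^2)\}=2x$ for $x\ge0$. This segment also extends, so $x^2$ is a ruling of $u$.

Now $u(1,1)$ equals both $0$ and $2$, a contradiction. ∎

*Proof of Proposition 4.1.* Suppose not. Then there are a compact interval $I'\subset(-\ell,\ell)$ and a set $N\subset[-r/4,r/4]$ of positive measure such that, for $s\in N$, the derivative $J_s$ exists and vanishes at some $\xi(s)\in I'$. Since $J_s$ is nonnegative on $I$ with mean $1$,
$$J_s=k(s)(x-\xi(s))^2,$$
with $k(s)$ bounded above and below by positive constants. All constants below are independent of the small parameter $t$.

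*Step 1: an almost minimizer.* Let $I''\subset(-\ell,\ell)$ be a compact interval containing $I'$ in its interior, and let $K=I''\times[-0.4r,0.4r]$. Choose a smooth $\eta$, compactly supported in $(-\ell,\ell)\times(-0.45r,0.45r)$, with $\eta=1$ near $K$.

For small $|t|$, the monotone family $P_s(x)+t\eta(x,P_s(x))$ defines a function $f_t$. It equals $f$ outside $\operatorname{supp}\eta$, converges uniformly to $f$, and equals $f(x,z-t)$ on $K$. By (2.4), $\mathcal A(f_t)$ is smooth in $t$. It has a local minimum at $t=0$, so $\mathcal A(f_t)\le\mathcal A(f)+Ct^2$.

Put $F_t=\max\{f,f_t\}$. Since $\mathcal A(\min\{f,f_t\})\ge\mathcal A(f)$, inequality (2.3) gives
$$\mathcal A(F_t)\le\mathcal A(f)+Ct^2. \tag{4.1}$$

*Step 2: cells.* Let $0<t<\ell$ and $s_0=-r/2$. As long as possible, let $s_i\le r/2$ be the least number greater than $s_{i-1}$ such that
$$D_i=P_{s_i}-P_{s_{i-1}}\quad\text{satisfies}\quad\min_ID_i=t.$$
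Call $[s_{i-1},s_i)$ a *cell*, and let $d_i$ be its length. Since $|P_s-s|\le2\ell$, we have $t\le d_i\le5\ell$, and the last $s_i$ exceeds $r/2-5\ell$. So the cells cover $N$, and each cell meeting $N$ has two neighbours.

We claim that for $s\in N$, the cell containing $s$ satisfies
$$D_i/d_i\to J_s\qquad\text{as }t\to0. \tag{4.2}$$
Along a sequence with $d_i\to0$, this is differentiability at $s$. Otherwise, pass to a subsequence along which the cells converge to $[a,b]\ni s$ with $a<b$. Then $P_b-P_a$ vanishes at some $x_0\in I$, so $\sigma\mapsto P_\sigma(x_0)$ is constant on $[a,b]$. Hence $J_s(x_0)=0$ and $x_0=\xi(s)$. The polynomial $(P_b-P_a)/(b-a)$ is nonnegative on $I$, has mean $1$, and vanishes at $\xi(s)$. It therefore equals $J_s$, which proves (4.2).

Let $t\to0$ along a sequence. By Egorov's theorem, we may shrink $N$ so that (4.2) is uniform on $N$ and still $|N|>0$. Call a cell *good* if it meets $N$ and
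$$d_i\ge\gamma\max\{d_{i-1},d_{i+1}\},\qquad\gamma=|N|/(4r).$$
The cells violating this inequality have total length at most $2\gamma r$. So the good cells have total length at least $|N|/2$. By (4.2), for small $t$ and uniformly over good cells,
$$D_i=t+k_i(x-\xi_i)^2,\qquad k_i\asymp d_i,\qquad \operatorname{dist}(\xi_i,I')\to0,\qquad\delta_i:=\sqrt{t/k_i}\to0.$$

*Step 3: a cell with small gain.* For good cells, the boxes
$$V_i=\{|x-\xi_i|<\delta_i/2,\ |z-P_{s_i}(x)|<t/2\}$$
lie in $K$. They are disjoint, because consecutive polynomials $P_{s_i}$ differ by at least $t$ on $I$.

Let $e_i\ge0$ be the supremum of $\mathcal A(F_t)-\mathcal A(G)$ over continuous $G$ that equal $F_t$ outside a compact subset of $V_i$ and satisfy $|G-f|\le\varepsilon_0(f,\operatorname{supp}\eta)$. Modifications in different boxes can be made simultaneously. So minimality and (4.1) give $\sum e_i\le Ct^2$. The sum of the $k_i$ over good cells is bounded below. Hence for each small $t$ we can choose a good cell with
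$$e_i\le Ct^2k_i. \tag{4.3}$$

*Step 4: rescaling.* For this cell, apply (2.1) with $P=P_{s_{i-1}}$, $\xi=\xi_i$, $\delta=\delta_i$, and the given $t$. Let $u_t$ be the transform of $f$. The box $V_i$ becomes $\hat V$, and on it $F_t$ becomes $\max\{u_t(x,z),u_t(x,z-1)\}$.

The rulings $P_s$ with $s_{i-2}\le s\le s_{i+1}$ become polynomials that are ordered on intervals exhausting $\mathbb R$. They include $0$ and $1+x^2$, and they cover the part of $O$ over these intervals. Their second derivatives are bounded by
$$C(d_{i-1}+d_i+d_{i+1})/k_i\le C'.$$
By (2.2) with $\lambda=1$, those that pass through a fixed compact subset of $O$ have bounded coefficients. Applying (2.2) to their differences, with $\lambda=|z-z'|^{1/2}$, gives locally
$$|u_t(x,z)-u_t(x,z')|\le C|z-z'|^{1/2}.$$
Also, $u_t$ is uniformly Lipschitz along these rulings. So a subsequence converges locally uniformly on $O$ to a function $u$. Limits of rulings are rulings, so Lemma 4.2 applies to $u$.

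Take $F$ and the test function from that lemma. Make the contact strict and add a small positive constant. This gives a smooth $\hat h$ and a disc $B\Subset\hat V$ such that:

- $\hat h<F$ on $\partial B$, and $\hat h>F$ at the centre of $B$;
- $\kappa_{\hat h}\ge c>0$ near the set $\{F\le y\le\hat h\}$ over $\overline B$.

By uniform convergence, the same holds with the transform of $F_t$ in place of $F$. The region above that graph and below $\hat h$ has volume bounded below.

Return to the original coordinates, and replace $F_t$ by $\max\{F_t,h\}$ over the image of $B$. This changes $F_t$ by $O(t/\delta_i)=O(k_i\delta_i)\to0$, so it is admissible in the definition of $e_i$. By (3.1), on the affected region $\vartheta_h$ is bounded and $\kappa_h\ge ck_i/\delta_i$. That region has volume at least $ct^2$. Lemma 3.1 gives
$$e_i\ge c\,t^2k_i/\delta_i .$$
Since $\delta_i\to0$, this contradicts (4.3). ∎

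## 5. A sharp second variation inequality

For $D\in\mathcal P$, define the polar form
$$D[x,x']=D(x)+\tfrac12D'(x)(x'-x).$$
It is symmetric, affine in each variable, and satisfies $D[x,x]=D(x)$.

**Proposition 5.1.** *Let $f$ be a minimizer. Let $P_s$, with $s$ in an open interval, be a Lipschitz family of rulings over a compact interval $I$. Suppose that for almost every $s$, $J_s=\partial_sP_s$ is positive in the interior of $I$. Then*
$$(P_{s'}-P_s)[x,x']\ge0\qquad\text{for all }s<s'\text{ and }x,x'\in I.$$

*Proof. Step 1: the variation.* Let $x_1<x_2$ be interior points of $I$. Let $\chi\colon I\to[0,1]$ be $C^{1,1}$, with $\chi=0$ for $x\le x_1$ and $\chi=1$ for $x\ge x_2$. Let $\tau(s)$ be smooth and compactly supported, and put $\rho(s)=s+\varepsilon\tau(s)$. For small $\varepsilon$, the family
$$g(x,s)=(1-\chi(x))P_s(x)+\chi(x)P_{\rho(s)}(x)$$
is nondecreasing in $s$. For $x\notin[x_1,x_2]$ it parametrizes the original graph. So it defines a function $G_\varepsilon$ that equals $f$ outside a fixed compact set and converges uniformly to $f$.

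Write $\theta=P_s''$, $J=J_s$, $D=P_{\rho(s)}-P_s$, and $\psi=\chi D$. Primes denote $x$-derivatives, except on $L$. As $\varepsilon\to0$, we have $D/\varepsilon\to\tau J$ boundedly almost everywhere, and $\partial_sD\to0$ in $L^1$. By (2.4), integrating over $x_1\le x\le x_2$,
$$\mathcal A(G_\varepsilon)-\mathcal A(f)=\iint\Big[L(\theta)\partial_s\psi+L'(\theta)\psi''(J+\partial_s\psi)+\tfrac12L''(\theta)J\psi''^2\Big]dx\,ds+o(\varepsilon^2).$$
Integrate the first term by parts in $s$, using $\partial_s\theta=J''$. The coefficient of $L'(\theta)$ becomes
$$\begin{aligned}\int_{x_1}^{x_2}(\psi''J-\psi J''+\psi''\partial_s\psi)\,dx&=\big[D'(J+\partial_sD)-DJ'\big](x_2)-\int_{x_1}^{x_2}\psi'\partial_s\psi'\,dx\\&=\partial_s\Big(W-\frac12\int_{x_1}^{x_2}\psi'^2dx\Big),\end{aligned}$$
where
$$W(s)=\int_s^{\rho(s)}(P_\sigma'-P_s')(x_2)\,J_\sigma(x_2)\,d\sigma.$$
Here $W/\varepsilon^2\to\frac12\tau^2J(x_2)J'(x_2)$ boundedly almost everywhere. Integrating by parts once more gives
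$$\mathcal A(G_\varepsilon)-\mathcal A(f)=\frac{\varepsilon^2}2\int L''(\theta)\,\tau^2\,\mathcal Q(\chi,J_s)\,ds+o(\varepsilon^2),$$
where, with $v=\chi J$,
$$\mathcal Q(\chi,J)=\int_{x_1}^{x_2}Jv''^2dx+J''\Big(\int_{x_1}^{x_2}v'^2dx-J(x_2)J'(x_2)\Big).$$
Since $\tau$ is arbitrary, minimality implies that $\mathcal Q(\chi,J_s)\ge0$ at every Lebesgue point of $s\mapsto J_s$, for all admissible $x_1,x_2,\chi$.

*Step 2: the choice of $\chi$.* Fix such a Lebesgue point with $J=J_s>0$ in the interior of $I$. Suppose that the polar form of $J$ is negative somewhere on $I^2$. It is positive on the interior diagonal and affine in each variable. So there are interior points $x_1<x^*$ with $J[x_1,x^*]=0$ and $J[x_1,x_2]<0$ for $x_2>x^*$.

Rescale $[x_1,x_2]$ to $[0,1]$, which multiplies $\mathcal Q$ by a positive factor. Then
$$J=a(1-x)^2+2bx(1-x)+cx^2,$$
where $a,b,c$ are the original values $J(x_1)$, $J[x_1,x_2]$, $J(x_2)$. As $x_2\downarrow x^*$, we have $b\uparrow0$, while $a$ and $c$ have positive limits. Set
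$$v=x^2\big(c+2b(1-x)\big),\qquad\text{so that}\qquad J-v=(1-x)^2(a+2bx).$$
For small $|b|$, the function $\chi=v/J$ is admissible. Direct integration gives
$$\int_0^1Jv''^2=\tfrac43c^2(a+c)+\tfrac43bc(a-4c)+O(b^2),$$
$$\int_0^1v'^2-J(1)J'(1)=-\tfrac23c^2+\tfrac43bc+O(b^2).$$
Since $J''=2(a+c)-4b$, we obtain
$$\mathcal Q=4abc+O(b^2)<0$$
for $x_2$ close to $x^*$. This is a contradiction.

Hence $J_s[x,x']\ge0$ on $I^2$ for almost every $s$. Integrating in $s$ finishes the proof. ∎

Suppose that $D[\cdot,\cdot]\ge0$ on $I^2$ and that $[x-\lambda,x+\lambda]\subset I$. Evaluating at the pairs $(x,x\pm\lambda)$ and $(x\pm\lambda,x\pm\lambda)$, with all choices of signs, gives
$$|D'(x)|\le\frac{2D(x)}\lambda,\qquad|D''|\le\frac{2D(x)}{\lambda^2}. \tag{5.1}$$

## 6. Proofs of the theorems

### Proof of Theorem A

In each local representation of $S$, the function $f$ is a minimizer, and hence a viscosity solution.

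(1)⇒(2). By Proposition 3.2, every point of $S$ lies on a horizontal segment in $S$, and a maximal such segment cannot end in $\Omega$.

(2)⇒(3). Put $f$ in standard position. By Propositions 4.1 and 5.1, estimate (5.1) holds for $D=P_{s'}-P_s$ whenever $-r/4<s<s'<r/4$. So exactly one ruling passes through each point near the origin. Let $\theta(x,z)$ be its slope.

By (5.1), $f$ and $\theta$ are Lipschitz in $z$ near the origin. Along each ruling, $\theta$ is constant and $f$ is affine with bounded slope $\theta$. So both functions are Lipschitz, and $f_x+ff_z=\theta$ almost everywhere.

(3)⇒(4) follows from the result of [BS] quoted in the introduction, and (4)⇒(1) was shown in Section 2. ∎

### Proof of Theorem B

By Theorem A, $S$ is ruled and $C^1_{\mathbb H}$. Take a local representation in standard position, with rulings $P_s$. These are now complete lines in $S$. Fix $|s_0|<r/4$ at which $J_{s_0}$ exists, and fix $R>\ell$.

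We first represent $S$ as a single graph near the part of the line $P_{s_0}$ over $[-R-1,R+1]$. At a point of this line, a local defining function satisfies $(X+P_{s_0}''Y)\phi=0$. Hence $Y\phi\ne0$, and $\phi$ is strictly monotone in $y$ nearby. The side on which $E$ lies is locally constant along the line, so it is constant. By compactness, $E$ coincides with the epigraph of a continuous function $f$ in a tube
$$|x|<R+1,\qquad|y-P_{s_0}'(x)|<a,\qquad|z-P_{s_0}(x)|<a',$$
where first $a$ and then $a'$ are chosen small.

For $s$ near $s_0$, the polynomial $P_s$ is a ruling of this $f$ over $[-R,R]$. By Theorem A, $f$ is locally Lipschitz, so $|J_s'|\le\Lambda|J_s|$ on $[-R,R]$ for some $\Lambda$. Since $J_s$ has mean $1$ on $I$, it is positive on $[-R,R]$. Proposition 5.1 now gives $J_{s_0}[x,x']\ge0$ on $[-R,R]^2$.

Letting $R\to\infty$ in (5.1) shows that $J_{s_0}\equiv1$. This holds for almost every $s_0$, so $P_s=P_0+s$ for $|s|<r/4$. Thus, near the origin, $S$ is the vertical plane $y=P_0'(x)$.

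It follows that $S$ is a locally finite union of disjoint, hence parallel, vertical planes. Suppose that there are at least two. We may assume that $y=0$ and $y=d$ are adjacent ones. Passing to the complement if necessary, we may also assume that $\{0<y<d\}\subset E$. Removing the box
$$\{|x|<R,\ 0<y<d,\ |z|<R^2\}$$
from $E$ removes perimeter $8R^3$ and adds $O(R^2)$. For large $R$ this contradicts minimality. So $S$ is a single plane.

By Section 2, each of the two special assumptions in the theorem excludes characteristic points. ∎

### Proof of Theorem C

For $D=a(1-x)^2+2b(1-x^2)+c(1+x)^2$ we have
$$D[x,x']=a(1-x)(1-x')+2b(1-xx')+c(1+x)(1+x').$$
Thus $a,b,c\ge0$ if and only if $D[\cdot,\cdot]\ge0$ on $[-1,1]^2$. In that case the polar form is positive on $(-1,1)^2$ unless $D=0$.

Suppose that $\Gamma_f$ is area-minimizing. By Theorem A, it is ruled and $f$ is locally Lipschitz. For a compact interval $I\subset(-1,1)$, parametrize all rulings by their means over $I$. As in the previous proof, $J_s>0$ on $I$ for almost every $s$. Apply Proposition 5.1 and let $I$ exhaust $(-1,1)$. This gives $a,b,c\ge0$, and (5.1) gives the stated Lipschitz bound.

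Conversely, suppose that $\Gamma_f$ is ruled and that the condition holds. By (5.1), $f$ is locally Lipschitz, so $E_f$ has locally finite perimeter. Suppose that a horizontal line $Q\in\mathcal P$ meets $\Gamma_f$ at abscissae $x_1\neq x_2$, on rulings $P$ and $\tilde P$. Then
$$P-Q=\lambda_1(x-x_1)^2,\qquad\tilde P-Q=\lambda_2(x-x_2)^2$$
for some constants $\lambda_1,\lambda_2$. So $(\tilde P-P)[x_1,x_2]=0$. This forces $P=\tilde P$, and then $Q=P$.

Hence every horizontal line is either a ruling or meets $\Gamma_f$ at most once. By [Y, §3.3], a set of locally finite perimeter minimizes perimeter in a convex open set if its restriction to almost every horizontal line has perimeter at most one there. This applies to $E_f$ in the slab. ∎
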